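\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Kazhdan groups of positive rank gradient]
{Cayley graph codes and Kazhdan groups of positive rank gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For every prime $p$ we construct a finitely presented group with
  property (T) and a chain of normal subgroups of indices $p^i$ along
  which the mod $p$ homology, and hence the number of generators, grows
  linearly in the index. The rate can be made arbitrarily close to
  Schreier's upper bound. The groups are obtained by placing expander
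  codes on a tower of Cayley graphs of finite $p$-groups.

  A variant gives a finitely presented Kazhdan group, with infinite
  profinite completion but not residually finite, whose rank gradient
  is positive along every chain.

  We also obtain Kazhdan groups whose subgroup growth and representation
  growth are at least exponential, and Kazhdan groups which violate the
  Golod-Shafarevich inequality with only linearly many relations.
\end{abstract}

\maketitle

\section{Introduction}

Let $d(\Gamma)$ be the minimal number of generators of a group
$\Gamma$, and let $d_p(\Gamma) = \dim H^1(\Gamma,\F_p) \le d(\Gamma)$.
By Schreier's formula, a subgroup of index $m$ needs at most
$(d(\Gamma)-1)m+1$ generators. Lackenby \cite{La1} introduced the {\em
rank gradient}
$$ \lim_{i \to \infty} \frac{d(\Gamma_i)-1}{[\Gamma:\Gamma_i]} $$
of a {\em chain} $\Gamma = \Gamma_0 > \Gamma_1 > \cdots$ of finite index
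subgroups, and related it to expanders and to splittings of groups.

Finite index subgroups of a group with Kazhdan's property (T) have
finite abelianization and do not split. Ab\'ert and Nikolov \cite{AN}
conjectured that property (T) forces the rank gradient to vanish. In
this direction, Hutchcroft and Pete \cite{HP} proved that infinite
Kazhdan groups have cost one. Sublinear growth of the rank for lattices
in higher rank simple Lie groups was established by Fr\k{a}czyk, Mellick
and Wilkens \cite{FMW}, after earlier work in \cite{AGN}.

A closely related problem is how fast the mod $p$ homology can grow.
Lackenby \cite{La2} showed that a finitely presented group with linear
growth of $d_p$ along a subnormal chain of $p$-power indices either is
large, or has property $(\tau)$ with respect to that chain. Examples
which are not large were given by Osin \cite{Os} and Schlage-Puchta
\cite{SP}, but they are neither finitely presented nor Kazhdan. The
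fastest growth for Kazhdan groups that we know of in the literature comes
from Ershov's Golod-Shafarevich groups \cite{Er1}. By Jaikin-Zapirain's
appendix to \cite{Er2}, these have at least $m^{m^\beta}$ subgroups of
index at most $m$, for some $\beta>0$ and infinitely many $m$.

In this article we show that property (T) is compatible with linear
growth, at nearly the rate of a free group:

\begin{thm} \label{homology}
  Let $p$ be a prime and $0<\eps<1$. There is a finitely presented
  group $\Gamma$ with property {\rm (T)} and a chain of normal subgroups
  $\Gamma_i$ with $[\Gamma:\Gamma_i] = p^i$ such that
  $$ d(\Gamma_i) \ge d_p(\Gamma_i) \ge
     (1-\eps)\, d(\Gamma)\, [\Gamma:\Gamma_i]
     \quad \text{for all $i \ge 0$.} $$
\end{thm}

For the number of generators, no special choice of subgroups is needed:

\begin{thm} \label{absolute}
  Let $0<\eps<1$. There is a finitely presented group $\Gamma^*$ with
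  property {\rm (T)} which has infinitely many finite index subgroups,
  and in which every finite index subgroup $H$ satisfies
  $$ d(H) \ge (1-\eps)\, d(\Gamma^*)\, [\Gamma^*:H]. $$
\end{thm}

These theorems settle the vanishing problem for general chains in the
negative. The chain in Theorem \ref{homology} has nontrivial
intersection, and $\Gamma^*$ is not residually finite. We do {\em not}
settle the problem for normal chains with trivial intersection (or Farber
chains), which is the version tied in \cite{AN} to the fixed price
problem. For such chains we show that no sublinear bound on the rank holds
uniformly.

Our starting point is the construction of Peyerimhoff and Vdovina
\cite{PV}. They represent a Kazhdan group $G$, with two generators and
three relations, by infinite unitriangular matrices over $\F_2$. The
matrices produce a tower of finite $2$-groups, and property (T) gives one
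spectral gap for the whole tower. We put a Tanner code \cite{Ta} on every
graph of such a tower, and we adjoin the symbols and parity checks to the
group as new generators and relations. The {\em rate} of the codes then
gives the homology, and the argument of Sipser and Spielman \cite{SS} for
their {\em distance} turns into a proof of property (T).

Codes have been linked to expansion of groups before. Alon, Lubotzky and
Wigderson \cite{ALW} and Meshulam and Wigderson \cite{MW} did so for
finite semidirect products, and Lackenby \cite{La2} derived good codes
from linear homology growth together with property $(\tau)$. We go in
the direction opposite to \cite{La2}.

Section \ref{main} defines the groups and proves property (T). The two
theorems are deduced in Section \ref{chains}. Section \ref{outlook}
contains applications to subgroup growth, expanders and the
Golod-Shafarevich inequality. Standard facts on property (T) can be found
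in \cite{BHV}.

\section{Parity check schemes of the group $\Gamma$}
\label{main}

Fix a prime $p$ and a finitely presented group $\Lambda$ with property
(T). A {\em scheme} for $\Lambda$ consists of elements $s_1,\dots,s_n \in
\Lambda$ (repetitions are allowed), a $k \times n$ matrix $h=(h_{lj})$
over $\F_p$, and numbers $0<\lambda<\delta<1$, such that:
\begin{itemize}
\item[(S1)] $\| \frac1n \sum_{j} \pi(s_j) \| \le \lambda$ for every
  unitary representation $\pi$ of $\Lambda$ without nonzero invariant
  vectors;
\item[(S2)] every nonzero vector in $\ker h \subset \F_p^n$ has at least
  $\delta n$ nonzero coordinates.
\end{itemize}

\begin{prop} \label{exist}
  For every $0<\eps<1$ there is a scheme for $\Lambda$ with
  $$ n-2k \ge (1-\eps)\,(n+d(\Lambda)). $$
\end{prop}

The proof is routine and is given in the Appendix.

Given a scheme, take new generators $a_1,\dots,a_n$ and put $b_j :=
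s_j^{-1} a_j s_j$. Let $\Gamma$ be the quotient of the free product of
$\Lambda$ with the free group on the $a_j$ by the relations
\begin{align}
  a_j^p = [a_i,a_j] = [b_i,b_j] &= 1 && (1 \le i,j \le n), \label{R1}\\
  \prod_j a_j^{h_{lj}} = \prod_j b_j^{h_{lj}} &= 1 && (1 \le l \le k),
  \label{R2}\\
  [a_i,\, s_j b_m s_j^{-1}] &= 1 && (1 \le i,j,m \le n). \label{R3}
\end{align}
The group $\Gamma$ is finitely presented and $d(\Gamma) \le
n+d(\Lambda)$. Sending all $a_j$ to $1$ defines a retraction $\Gamma \to
\Lambda$, by which we view $\Lambda$-modules as $\Gamma$-modules. The
preimage of a subgroup $L \le \Lambda$ is denoted by $\Gamma_L$.

By a {\em representation over a division ring $D$} we mean a finite
dimensional right vector space over $D$ with a linear left action of the
group. Theorem \ref{homology} only uses $D = \F_p$.

\begin{thm} \label{scheme}
  For every scheme, the following statements hold.
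  \begin{itemize}
  \item[(a)] The group $\Gamma$ has property {\rm (T)}.
  \item[(b)] Let $W$ be a representation of $\Lambda$ over a division
    ring $D$ of characteristic $p$. Then the space
    $$ C(W) := \Big\{ w \in W^n \ \Big|\
       \sum_j h_{lj} w_j = \sum_j h_{lj}\, s_j^{-1} w_j = 0
       \text{ for all $l$} \Big\} $$
    has dimension at least $(n-2k) \dim W$, and it embeds $D$-linearly
    in $H^1(\Gamma,W)$.
  \end{itemize}
\end{thm}

\begin{rmk}
  Let $W$ be the space of $\F_p$-valued functions on a finite quotient
  $Q$ of $\Lambda$. Form the bipartite Cayley graph in which the edge
  $(x,j)$ joins the left vertex $x \in Q$ to the right vertex
  $s_j^{-1}x$, and write $w_j(x)$ on this edge. Then $C(W)$ is the Tanner
  code of this graph: the symbols around every vertex have to lie in
  $\ker h$.
\end{rmk}

We first record what part (b) says about subgroups.

\begin{cor} \label{dp}
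  If $L \le \Lambda$ has finite index, then
  $$ d_p(\Gamma_L) \ge (n-2k)\,[\Gamma:\Gamma_L]. $$
\end{cor}

\begin{proof}
  Take $W = \F_p[\Lambda/L]$. By Shapiro's lemma, $H^1(\Gamma,W)$ is
  isomorphic to $H^1(\Gamma_L,\F_p)$.
\end{proof}

We now turn to the proof of Theorem \ref{scheme}. Put
$$ A := \langle a_1,\dots,a_n \rangle, \quad
   B := \langle b_1,\dots,b_n \rangle, \quad B_j := s_j B s_j^{-1}. $$
By \eqref{R1}, these are finite elementary abelian subgroups of $\Gamma$.
We have $a_j \in A \cap B_j$, and $A$ commutes with $B_j$ by \eqref{R3}.

Let $\pi$ be a unitary representation of $\Gamma$ on a Hilbert space
$\Hh$. For a finite subgroup $F \le \Gamma$, let
$$ P_F := 1 - \frac{1}{|F|} \sum_{f \in F} \pi(f) $$
be the projection onto the orthogonal complement of the $F$-invariant
vectors. Let $E$ be the orthogonal projection onto the space
$\Hh^\Lambda$ of $\Lambda$-invariant vectors, and let $T := \frac1n
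\sum_j \pi(s_j)$. Condition (S1) gives
\begin{equation} \label{gap}
  \| T-E \| \le \lambda.
\end{equation}
We consider the following positive operator on $\Hh^\Lambda$:
$$ \Delta := \tfrac12\, E\,(P_A+P_B)\big|_{\Hh^\Lambda}. $$
A vector lies in its kernel exactly if it is invariant under $\Lambda$,
$A$ and $B$. Hence $\ker \Delta = \Hh^\Gamma$.

The next inequality has the same form as Ozawa's criterion \cite{Oz} for
the group Laplacian. Its proof is an operator version of the distance
estimate in \cite{SS}.

\begin{prop} \label{ineq}
  We have $\Delta^2 \ge (\delta-\lambda)\,\Delta$.
\end{prop}

\begin{proof}
  A character $\chi$ of $A$ has the form $\chi(a_j) = \zeta^{c_j}$, where
  $\zeta$ is a fixed primitive $p$-th root of unity. By \eqref{R2}, the
  vector $(c_j)$ lies in $\ker h$. So, by (S2), a nontrivial character is
  nontrivial on $a_j$ for at least $\delta n$ indices $j$. The same
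  applies to $B$ and the $b_j$. Decomposing $\Hh$ into character spaces
  of $A$, respectively of $B$, we obtain
  \begin{equation} \label{local}
    \frac1n \sum_j P_{\langle a_j \rangle} \ge \delta P_A, \qquad
    \frac1n \sum_j P_{\langle b_j \rangle} \ge \delta P_B.
  \end{equation}

  Let $\xi \in \Hh^\Lambda$ and put
  $$ u := P_A \xi, \quad v := P_B \xi, \quad
     \mu := \frac1n \sum_j \| P_{\langle a_j \rangle} \xi \|^2. $$
  Note that $\langle \Delta\xi,\xi \rangle = \frac12(\|u\|^2+\|v\|^2)$
  and $\Delta\xi = \frac12(Eu+Ev)$. Since $\pi(s_j)$ fixes $\xi$, we have
  $\| P_{\langle b_j \rangle} \xi \| = \| P_{\langle a_j \rangle} \xi
  \|$. Therefore \eqref{local} gives $\mu \ge \delta \|u\|^2$ and $\mu
  \ge \delta \|v\|^2$, so that
  \begin{equation} \label{lower}
    \mu \ge \delta\, \langle \Delta\xi,\xi \rangle.
  \end{equation}

  The projections $P_A$ and $P_{B_j}$ commute, so their product is the
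  projection onto the intersection of their ranges. Both ranges contain
  the range of $P_{\langle a_j \rangle}$, because $a_j \in A \cap B_j$.
  Using $P_{B_j} = \pi(s_j) P_B\, \pi(s_j)^{-1}$, we get
  $$ \| P_{\langle a_j \rangle} \xi \|^2 \le
     \langle P_A P_{B_j} \xi, \xi \rangle
     = \langle \pi(s_j) v, u \rangle. $$
  We average over $j$ and apply \eqref{gap}:
  \begin{align*}
    \mu \le \langle Tv,u \rangle
    &\le \operatorname{Re} \langle Ev,Eu \rangle + \lambda \|u\| \|v\| \\
    &\le \tfrac14 \|Eu+Ev\|^2 + \tfrac{\lambda}{2} (\|u\|^2+\|v\|^2) \\
    &= \langle \Delta^2 \xi,\xi \rangle
       + \lambda\, \langle \Delta\xi,\xi \rangle.
  \end{align*}
  Together with \eqref{lower}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scheme}]
  (a) Suppose that $\pi$ has a sequence $\xi_m$ of almost invariant unit
  vectors, but that $\Hh^\Gamma = 0$. By Proposition \ref{ineq}, the
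  spectrum of $\Delta$ is contained in $\{0\} \cup
  [\delta-\lambda,\infty)$. As $\ker \Delta = 0$, it follows that $\Delta
  \ge \delta-\lambda > 0$.

  On the other hand, \eqref{gap} gives
  $$ (1-\lambda)\, \| \xi_m - E\xi_m \| \le \| \xi_m - T\xi_m \| \to 0.$$
  Thus the vectors $E\xi_m \in \Hh^\Lambda$ are almost invariant, and
  their norms tend to $1$. Since $A$ and $B$ are finite, $P_A E\xi_m$ and
  $P_B E\xi_m$ tend to $0$. So $\Delta E \xi_m \to 0$, a contradiction.

  (b) The space $C(W)$ is the kernel of a $D$-linear map $W^n \to
  W^{2k}$, which gives the bound on its dimension. For $w \in C(W)$,
  consider the assignment
  \begin{equation} \label{hom}
    g \mapsto (0,g) \ \ (g \in \Lambda), \qquad a_j \mapsto (w_j,1),
  \end{equation}
  with values in $W \rtimes \Lambda$. It sends $b_j$ to
  $(s_j^{-1}w_j,1)$. The relations \eqref{R1} and \eqref{R3} are
  respected because $W$ is an abelian normal subgroup with $pW=0$. The
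  relations \eqref{R2} are respected by the definition of $C(W)$. So
  \eqref{hom} defines a homomorphism on $\Gamma$. Its first component is
  a cocycle $c_w \colon \Gamma \to W$, which depends $D$-linearly on $w$
  and satisfies $c_w(a_j) = w_j$. Every coboundary vanishes on the $a_j$,
  since they act trivially on $W$. Hence $w \mapsto [c_w]$ is injective.
\end{proof}

\section{Construction of chains with positive rank gradient}
\label{chains}

We need a finitely presented Kazhdan group $\Lambda$ with a chain of
normal subgroups of $p$-power index. For $p=2$, we take the group $G$ of
\cite{PV}. Its subgroups $N_i$, defined by the vanishing of the first $i$
upper block diagonals, are normal, and their indices are powers of $2$
tending to infinity \cite[Section 3]{PV}. For odd $p$, we take the kernel
of ${\rm SL}_3(\Z) \to {\rm SL}_3(\F_p)$ with its congruence subgroups of
levels $p^i$. In both cases we refine the chain by chief series of the
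finite quotients. This yields normal subgroups
$$ \Lambda = L_0 > L_1 > L_2 > \cdots, \qquad [\Lambda:L_i] = p^i. $$

\begin{proof}[Proof of Theorem \ref{homology}]
  Choose a scheme for $\Lambda$ as in Proposition \ref{exist}, and put
  $\Gamma_i := \Gamma_{L_i}$. The group $\Gamma$ has property (T) by
  Theorem \ref{scheme}, and Corollary \ref{dp} gives
  \[ d_p(\Gamma_i) \ge (n-2k)\,p^i \ge (1-\eps)\, d(\Gamma)\, p^i.
     \qedhere \]
\end{proof}

For Theorem \ref{absolute}, we add relations which kill the $a_j$ in
every finite quotient, but keep the codes over a suitable division ring.
This requires an auxiliary group, which is constructed in the Appendix.

\begin{lemma} \label{sigma}
  There are a finitely presented Kazhdan group $\Sigma$ without
  nontrivial finite quotients, a nonzero representation $V$ of $\Sigma$
  over a division ring $D$ of characteristic $3$, and an element $z \in
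  \Sigma$ acting on $V$ as $-1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{absolute}]
  Let $p=3$ and $\Lambda := G \times \Sigma$, where $G$ acts trivially on
  $V$. Choose a scheme for $\Lambda$ as in Proposition \ref{exist}, and
  let $\Gamma^*$ be the quotient of the resulting group $\Gamma$ by the
  relations
  \begin{equation} \label{R4}
    z a_j z^{-1} = a_j^{-1} \qquad (1 \le j \le n).
  \end{equation}
  Then $\Gamma^*$ is finitely presented, has property (T) and still
  retracts onto $\Lambda$. In particular, it maps onto $G$ and has
  infinitely many finite index subgroups.

  In a finite quotient of $\Gamma^*$, the image of $\Sigma$ is trivial.
  There \eqref{R4} gives $a_j^2=1$, and $a_j^3=1$ then gives $a_j=1$. So
  every finite index subgroup $H \le \Gamma^*$ contains the normal
  closure of the $a_j$, and is the preimage of a subgroup $L \le
  \Lambda$ of the same index.

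  Put $W := \F_3[\Lambda/L] \otimes_{\F_3} V$, with the diagonal action
  of $\Lambda$. As $\Sigma$ acts trivially on $\Lambda/L$, the element
  $z$ acts on $W$ as $-1$. Hence the homomorphisms \eqref{hom} also
  respect \eqref{R4}, and $C(W)$ embeds in $H^1(\Gamma^*,W)$. The
  $\Gamma^*$-module $W$ is induced from the restriction of $V$ to $H$.
  Since the index is finite, Shapiro's lemma gives $H^1(\Gamma^*,W) \cong
  H^1(H,V)$. A cocycle on $H$ is determined by its values on a generating
  set. Therefore
  $$ d(H) \dim V \ge \dim H^1(H,V) \ge \dim C(W)
     \ge (n-2k)\,[\Gamma^*:H] \dim V. $$
  It remains to divide by $\dim V$ and to use $d(\Gamma^*) \le
  n+d(\Lambda)$.
\end{proof}

\begin{rmk}
  One cannot replace $d(H)$ by $d_p(H)$ in Theorem \ref{absolute}.
  Lackenby \cite{La3} proved that a finitely presented group with linear
  growth of $d_p$ along its derived $p$-series is large, and a large
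  group does not have property {\rm (T)}.
\end{rmk}

\section{Further properties of the group $\Gamma$ and its pro-$p$
  completion}
\label{outlook}

In this section, $\Gamma$ and $\Gamma_i$ are the groups from the proof of
Theorem \ref{homology}. Since $n-2k$ is a positive integer, we have
\begin{equation} \label{lin}
  d_p(\Gamma_i) \ge p^i.
\end{equation}
Let $\overline\Gamma$ be the image of $\Gamma$ in its pro-$p$ completion
$\widehat\Gamma_p$. It is a residually $p$ group with property (T).

\begin{thm} \label{further}
  The following statements hold.
  \begin{itemize}
  \item[(a)] There is $c>1$ such that, for all large $m$, each of
    $\Gamma$ and $\widehat\Gamma_p$ has at least $c^m$ subgroups of index
    at most $m$, and at least $c^m$ inequivalent irreducible unitary
    representations of dimension at most $m$.
  \item[(b)] There is a constant $C$ such that each of the Kazhdan groups
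    $\Gamma_i$ has a presentation with at most $C\, d_p(\Gamma_i)$
    relations.
  \item[(c)] The finite $p$-groups $Q_i :=
    \Gamma/[\Gamma_i,\Gamma_i]\Gamma_i^p$ have Cayley graphs forming a
    family of expanders of bounded degree, and $Q_i$ has an elementary
    abelian normal subgroup of index at most $\log_p |Q_i|$.
  \item[(d)] For every function $f$ with $f(m)/m \to 0$, the group
    $\overline\Gamma$ has a chain of normal subgroups $H_j$ with trivial
    intersection such that $d_p(H_j) \ge f([\overline\Gamma:H_j])$ for
    all $j \ge 1$.
  \end{itemize}
\end{thm}

\begin{proof}
  (a) Choose $i$ with $p^{i+1} \le m < p^{i+2}$. By \eqref{lin}, the
  group $\Gamma_i$ has at least $p^{p^i-1}$ normal subgroups of index
  $p$, and at least $p^{p^i}$ characters of order dividing $p$. By
  Frobenius reciprocity, each of these characters occurs in the
  restriction of an irreducible representation of $Q_i$ of dimension at
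  most $p^i$. Such a representation contains at most $p^i$ of them. So
  there are at least $p^{p^i-i}$ such representations. Both counts take
  place in the finite $p$-group $Q_i$, and $p^i > m/p^2$.

  (b) If $\Gamma$ has a presentation with $C$ relations, the
  Reidemeister-Schreier method gives a presentation of $\Gamma_i$ with
  $Cp^i$ relations. Now apply \eqref{lin}.

  (c) The Cayley graphs with respect to a fixed finite generating set of
  $\Gamma$ are expanders by property (T). The image of $\Gamma_i$ in
  $Q_i$ is elementary abelian, of index $p^i$ and of order at least
  $p^{p^i}$.

  (d) The image $\overline\Gamma_i$ of $\Gamma_i$ has index $p^i$ and
  still satisfies \eqref{lin}, since $Q_i$ is a quotient of
  $\overline\Gamma$. Let $K_1 > K_2 > \cdots$ be normal subgroups of
  $\overline\Gamma$ of finite indices $m_j$, with trivial intersection.
  Fix $j$ and put $H := K_j \cap \overline\Gamma_i$. Then $p^i \le
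  [\overline\Gamma:H] \le m_j p^i$, and the image of $H$ in
  $H_1(\overline\Gamma_i,\F_p)$ has index at most $m_j$. For all large
  $i$ we get
  $$ d_p(H) \ge p^i - \log_p m_j \ge \frac{[\overline\Gamma:H]}{2m_j}
     \ge f([\overline\Gamma:H]). $$
  So we can take $H_j := K_j \cap \overline\Gamma_{i_j}$ for a
  sufficiently fast growing sequence $i_j$.
\end{proof}

Parts (a) to (c) can be compared with general bounds. A finitely
generated pro-$p$ group has at most exponential subgroup growth
\cite{LS}, so $\widehat\Gamma_p$ has the largest possible growth type. By
(b), the pro-$p$ completions of the $\Gamma_i$ have $d \to \infty$
generators and $r \le Cd$ relations. So, for large $i$, they violate the
Golod-Shafarevich inequality $r \ge d^2/4$. The linear order cannot be
improved, since finite abelianization forces $r \ge d$. Finally, Lubotzky
and Weiss \cite{LW} showed that, in a family of expanding groups, the
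order of $H/[H,H]$ is at most exponential in the index of a subgroup $H$.
By (c), this order of growth is attained by $p$-quotients of a single
Kazhdan group.

\begin{rmk}
  Linear growth of $d_p$ also occurs in torsion-free hyperbolic Kazhdan
  groups. By Ollivier and Wise \cite{OW}, every finitely presented group
  is the quotient of a torsion-free hyperbolic group by a normal subgroup
  with property {\rm (T)}. Applied to $\Gamma$, this gives an extension
  of a Kazhdan group by a Kazhdan group, which is again Kazhdan. The
  preimages of the $\Gamma_i$ satisfy \eqref{lin}.
\end{rmk}

We end with two questions which our construction does not answer.

\begin{question}
  Can a Kazhdan group have positive rank gradient along a chain of normal
  subgroups with trivial intersection?
\end{question}

By \cite{AN} and \cite{HP}, such a group would not have fixed price.

\begin{question}
  Is the subgroup growth of every Kazhdan group at most exponential?
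\end{question}

\section{Appendix}

Here we supply the two proofs postponed above.

\begin{proof}[Proof of Proposition \ref{exist}]
  We use the Gilbert-Varshamov argument for (S2). Choose $0<\delta<1$ so
  small that $(ep/\delta)^\delta < p^{\eps/4}$, and put $k := \lfloor
  \eps n/4 \rfloor$. The number of vectors in $\F_p^n$ with fewer than
  $\delta n$ nonzero coordinates is at most $(ep/\delta)^{\delta n}$. For
  large $n$, this is less than $p^k$. A given nonzero vector lies in the
  kernel of a uniformly random $k \times n$ matrix with probability
  $p^{-k}$. So a matrix satisfying (S2) exists for all large $n$.

  Put $\lambda := \delta/2$. Let $S$ be a finite symmetric generating set
  of $\Lambda$ with Kazhdan constant $\kappa>0$, and let $\pi$ be a
  unitary representation without nonzero invariant vectors. The operator
  $$ M := \frac{1}{2|S|} \sum_{s \in S} (1+\pi(s)) $$
  is positive, and
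  $$ \langle (1-M)\xi,\xi \rangle
     = \frac{1}{4|S|} \sum_{s \in S} \| \pi(s)\xi-\xi \|^2
     \ge \frac{\kappa^2}{4|S|}\, \|\xi\|^2. $$
  Thus $\|M^t\| \le \lambda$ for all large $t$, independently of $\pi$.
  Expanding the power, we have $M^t = \frac1n \sum_j \pi(s_j)$, where $n
  = (2|S|)^t$ and the $s_j \in \Lambda$ do not depend on $\pi$. This
  gives (S1).

  Finally, take $t$ so large that also $d(\Lambda) \le \eps n/2$. Then
  \[ n-2k \ge (1-\tfrac{\eps}{2})\,n \ge (1-\eps)(1+\tfrac{\eps}{2})\,n
     \ge (1-\eps)(n+d(\Lambda)). \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{sigma}]
  Consider Baumslag's group
  $$ K := \langle\, y,t \mid (t^{-1}yt)^{-1}\, y\, (t^{-1}yt) = y^2
     \,\rangle. $$
  It is a torsion-free one-relator group, and $y \neq 1$ by the
  Freiheitssatz. All finite quotients of $K$ are cyclic \cite{Ba}, so $y$
  is trivial in each of them. Let $R$ be the ring obtained from $\F_3[K]$
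  by freely adjoining an element $u$ with $u(1-y)=1$. It is a finitely
  presented ring. In a finite quotient ring of $R$ we have $y=1$, and
  hence $1=0$. So $R$ has no proper ideal of finite index.

  The group algebra of a torsion-free one-relator group over a field
  embeds in a division ring \cite{LL}. Let $D \supset \F_3[K]$ be such a
  division ring. Sending $u$ to $(1-y)^{-1}$ defines a homomorphism $R
  \to D$.

  Let $\Sigma := {\rm St}_4(R)$ be the Steinberg group, with its usual
  generators $x_{ij}(r)$. The group ${\rm St}_4(R)$ is finitely presented
  for every finitely presented ring $R$ \cite{KM}, and it has property
  (T) for every finitely generated ring $R$ \cite{EJ}. It acts on the
  column space $V := D^4$ by elementary matrices. Its image contains
  ${\rm SL}_4(\F_3)$, so some $z \in \Sigma$ acts as $-1$.

  Now let $N$ be a normal subgroup of finite index in $\Sigma$. The sets
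  $I_{ij} := \{ r \in R \mid x_{ij}(r) \in N \}$ are additive subgroups
  of finite index. For distinct $i,j,l$, the relation
  $[x_{ij}(r),x_{jl}(r')] = x_{il}(rr')$ gives
  $$ I_{ij} R \subset I_{il}, \qquad R\, I_{jl} \subset I_{il}. $$
  Hence all the $I_{ij}$ coincide with one two-sided ideal of finite
  index. This ideal must be $R$, and so $N = \Sigma$.
\end{proof}

\end{document}
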